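\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title{Algebraic dynamics of skew products with two-dimensional fibers}
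\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of finite transcendence degree over $\Q$, let $g:X\dra X$ be a dominant rational self-map, and let $f:Y\dra Y$ be a dominant rational self-map lying over $g$, with fibers of dimension at most two. No condition is imposed on the maps between the fibers. We prove that if the points with a Zariski dense orbit under $g$ are dense in the adelic topology, then either the same is true for $f$, or $f$ has a nonconstant invariant rational function. We also treat fibers of any dimension when the fiber maps have bounded degrees or large topological degree. As a consequence, the Zariski dense orbit conjecture holds in every dimension for block triangular rational maps with blocks of size at most two, and for all rational self-maps of smooth projective varieties $Y$ of irregularity at least $\dim Y-2$.
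\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}

Throughout, $k$ is an algebraically closed field of characteristic $0$, and varieties are irreducible. A \emph{pair} $(X,g)$ consists of a $k$-variety and a dominant rational self-map. We write $k(X)^g$ for its field of invariant rational functions, and $Z_x$ for the Zariski closure of the orbit of a point $x$.

An \emph{extension} $\pi:(Y,f)\to(X,g)$ is a dominant rational map with $\pi\circ f=g\circ\pi$. Its relative dimension is $n=\dim Y-\dim X$. A \emph{multisection} is a subvariety of $Y$ of dimension $\dim X$ which dominates $X$. An extension is a \emph{fibration} if its generic fiber is geometrically irreducible. Birational changes put any fibration in the following \emph{standard form}:
\begin{itemize}
\item $X$ is smooth and affine, $Y$ is closed in $X\times\P^N$, and $\pi$ is smooth with irreducible fibers $Y_x$;
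\item $f$ is an \'etale morphism on a dense open set $Y^0\subseteq Y$, and $g$ is an \'etale morphism on $X^0:=\pi(Y^0)$.
\end{itemize}
The set $Y^0$ may be shrunk at will. When we replace $f$ by $f^m$, we replace $Y^0$ by $\bigcap_{j<m}f^{-j}(Y^0)$.

We denote by $F^m_x:Y_x\dra Y_{g^m(x)}$ the restriction of $f^m$. For general $x$, the map $F_x=F^1_x$ has topological degree $\delta:=\deg f/\deg g$, and we let $d_r(m)$ be the degree of the strict preimage under $F^m_x$ of a general linear subspace of codimension $r$.

\subsection{Zariski dense orbits}

Our subject is the following conjecture of Medvedev--Scanlon \cite{MS} and Amerik--Campana \cite{AC}, which extends one of Zhang \cite{Zhang}.

\begin{con}\label{con}
If $k(X)^g=k$, then some point of $X(k)$ has a well-defined Zariski dense orbit under $g$.
\end{con}

\begin{defi}
A pair $(X,g)$ is \emph{good} if $k(X)^g\ne k$, or if each dense open subset of $X$ contains an entire Zariski dense orbit. When $k$ has finite transcendence degree, the pair is \emph{adelically good} if $k(X)^g\neq k$, or if the points with a well-defined Zariski dense orbit are dense for Xie's adelic topology on $X(k)$.
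\end{defi}

We recall this topology in Section~\ref{ss:adelic}. Adelically good pairs are good. Ghioca and Xie \cite[Theorem~1.4]{GX} proved that goodness passes from $(X,g)$ to each skew-linear map $(x,y)\mapsto(g(x),A(x)y)$ with $A\in\GL_N(k(X))$. Our main result removes every hypothesis on the fiber maps when the fibers are curves or surfaces.

\begin{thm}\label{thm:main}
Let $(Y,f)\to(X,g)$ be any extension of relative dimension at most $2$. If $(X,g)$ is adelically good, then so is $(Y,f)$.
\end{thm}

The preparations for the proof also give the following statement, in which the fibers have any dimension.

\begin{thm}\label{thm:high}
Let $(Y,f)\to(X,g)$ be a fibration of relative dimension $n\ge1$. Assume that either
\begin{enumerate}
\item[(i)] the sequence $d_1(m)$ is bounded; or
\item[(ii)] for each $0\le r<n$ there is $m\geq1$ with $d_r(m)<\delta^m$.
\end{enumerate}
If $(X,g)$ is adelically good, then so is $(Y,f)$. In case \emph{(i)}, and over any $k$, if $(X,g)$ is good, then so is $(Y,f)$.
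\end{thm}

The last assertion contains the theorem of Ghioca and Xie. Fiberwise endomorphisms of $\P^n$ of degree $q$ have $d_r(m)=q^{rm}$, so they satisfy (i) if $q=1$ and (ii) if $q\ge2$. The two theorems can be applied repeatedly, and they yield results with no hypothesis on a base.

\begin{cor}\label{cor:main}
Over any $k$, the following pairs are good. In particular they satisfy Conjecture~\ref{con}.
\begin{enumerate}
\item[(1)] Every dominant rational self-map of $\A^{N_1}\times\dots\times\A^{N_s}$ of the form
$$(y_1,\dots,y_s)\mapsto\bigl(f_1(y_1),f_2(y_1,y_2),\dots,f_s(y_1,\dots,y_s)\bigr),$$
where for each $i$, either $N_i\le2$, or $f_i$ extends to an endomorphism of $\P^{N_i}$ over the field $k(y_1,\dots,y_{i-1})$.
\item[(2)] Every pair $(Y,f)$ with $Y$ smooth and projective and $h^1(Y,\OO_Y)\ge\dim Y-2$.
\end{enumerate}
\end{cor}

\begin{rem}\label{rem:scope}
Theorem~\ref{thm:main} without the bound on the relative dimension would say that every pair is adelically good. We do not prove this. Already for $n=3$, our method does not exclude orbit closures which are families of curves over $X$.

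For a general base, one step in the proof of Theorem~\ref{thm:main} (Proposition~\ref{pro:covers}) uses two theorems from the recent preprints \cite{OAIa,OAIb,OAIc}. They are stated in Section~\ref{ss:covers}. Theorem~\ref{thm:high} does not use them. By Lemma~\ref{lem:classical}, neither does Corollary~\ref{cor:main}(2), nor Corollary~\ref{cor:main}(1) when all $N_i\le 2$.
\end{rem}

\subsection{Previous results on the existence of Zariski dense orbits}

Conjecture~\ref{con} holds when $k$ is uncountable \cite{AC}. Over countable fields, Medvedev and Scanlon \cite{MS} proved it for coordinatewise polynomial maps. Xie \cite{Xie25} introduced the adelic topology and conjectured that, when $k(X)^g=k$, the points with a dense orbit contain a nonempty adelic open set. This implies adelic goodness. It is known for endomorphisms of smooth projective surfaces and of abelian varieties \cite{Xie25}, and for endomorphisms of semiabelian varieties \cite{JSXZ}.

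The extension theorem closest to ours is due to Jia, Shibata, Xie and Zhang \cite[\S7]{JSXZ}. They showed that the adelic conjecture is stable under extension by a polynomial map in one variable. This gives Corollary~\ref{cor:main}(1) when all $N_i=1$ and $f_i$ is a polynomial in $y_i$ for $i\geq 2$. Kamensky and Moosa \cite{KM} studied isotrivial systems, which are close in spirit to \cite{GX} and to Theorem~\ref{thm:high}(i). Matsuzawa--Wang \cite{MW} and Matsuzawa--Xie \cite{MX} used heights to produce dense orbits over $\overline\Q$ under inequalities between dynamical degrees. Theorem~\ref{thm:main} assumes no relation between the degrees on the base and those on the fibers.

Several of our tools come from earlier work. The combination of Hrushovski's periodic points with $p$-adic interpolation is Amerik's \cite{Amerik}. The idea of forcing an orbit closure to contain a whole fiber of $f$ is due to Xu \cite[Proposition~3.7]{Xu}, who uses Hilbert irreducibility. Proposition~\ref{pro:total} is an adelic variant of it, and Theorem~\ref{thm:high}(ii) is a short consequence. Proposition~\ref{pro:types} adapts the work of Diller and Favre \cite{DF} to twisted maps in the sense of \cite{AX}. The use of two iterates to control degree growth modulo $p$ follows \cite{Xie15}.

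\subsection{Invariant multisections}

The hard case of Theorem~\ref{thm:main} is the one where the fiber maps are birational. We must then exclude the possibility that every algebraic point lies on an invariant multisection, with no bound on its degree. We do not bound these degrees. Instead we prove that suitable Galois conjugate multisections carry the same dynamics.

\begin{thm}\label{thm:conj}
Assume that $k$ has finite transcendence degree and that $k(X)^g=k$. There is an integer $M_0$, depending only on $(X,g)$, with the following property. Let $(Y,f)\to(X,g)$ be a fibration in standard form with $\delta=1$, defined over a field $K$ with $\overline K=k$. Let $x\in X(K)$, let $M\ge M_0$, and let $y_1,\dots,y_M\in Y_x(k)$. Suppose that
\begin{itemize}
\item there is a surjection $\Gal(k/K)\to\mathfrak S_M$ for which $\sigma(y_i)=y_{\sigma(i)}$;
\item the orbit of $y_1$ lies in $Y^0$, and $Z_{y_1}$ is a multisection.
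\end{itemize}
Then for each $i$ there is a birational map $\psi:Z_{y_1}\dra Z_{y_i}$ over $X$, regular along the orbit of $y_1$, such that $\psi(f^j(y_1))=f^j(y_i)$ for all $j\geq 0$.
\end{thm}

To prove Theorem~\ref{thm:main}, we choose two conjugate points whose $p$-adic orbits are so different that no such $\psi$ can exist.

\subsection{The plan of the paper}

In Section~\ref{s:orbits} we study the orbit closure of an adelically general point and prove Theorem~\ref{thm:high}. Section~\ref{s:multi} contains the proof of Theorem~\ref{thm:conj}. In Section~\ref{s:surf} we analyze birational fiber maps of surfaces, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. From now on $k$ has finite transcendence degree unless we say otherwise.

\section{Zariski dense orbits}\label{s:orbits}

\subsection{Adelic sets}\label{ss:adelic}

Let $W$ be a smooth variety with a model over a finitely generated field $K$ such that $\overline K=k$. A \emph{local condition} $(\iota,U)$ consists of an embedding $\iota:K\to\C_p$, where $p\le\infty$ and $\C_\infty=\C$, and a nonempty open set $U\subseteq W_\iota(\C_p)$. A point $w\in W(k)$ \emph{satisfies} it if some extension of $\iota$ to $k$ sends $w$ into $U$. The points satisfying finitely many given local conditions form a \emph{basic set} over $K$. It is Galois invariant, and it contains a basic set over any finite extension of $K$.

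We call a subset of $V(k)$ \emph{large} if it contains $\rho(B)$ for some dominant morphism $\rho:W\to V$ and some basic set $B\subseteq W(k)$. These are the sets with nonempty interior for the adelic topology of \cite[\S3]{Xie25}. So a set is adelically dense when it meets every large set. The topology refines the Zariski topology and makes $V(k)$ irreducible. Morphisms are continuous for it, and flat morphisms are open. Consequently:
\begin{itemize}
\item dense Zariski open sets and finite intersections of large sets are large;
\item images and preimages of large sets under dominant maps are large;
\item for a fibration in standard form and a large set $A\subseteq Y(k)$, the points $x$ such that $A\cap Y_x$ is large in $Y_x$ form a large subset of $X(k)$.
\end{itemize}

\begin{lem}\label{lem:sym}
Let $B$ be a basic set over $K$ in a smooth variety $W$ of positive dimension, and let $M_0\geq1$. Then $B$ contains a Galois orbit $\{w_1,\dots,w_M\}$, with $M\ge M_0$, on which $\Gal(k/K)$ induces the full symmetric group.
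\end{lem}

\begin{proof}
We may assume that $W$ is affine. Let $(\iota_i,U_i)$ be the conditions defining $B$. Algebraic points are dense in $W_{\iota_i}(\C_{p_i})$, so each condition is satisfied by some $u_i\in W(k)$. By Bertini's theorem, a smooth geometrically irreducible $K$-curve $C\subseteq W$ passes through all the $u_i$. On its smooth completion, choose a reduced very ample divisor $D$ over $K$, of degree $M\ge M_0$, which is supported in $C$ and contains the $u_i$.

Parametrize an affine chart of $|D|$ by $t\in\A^e$, with $D_0=D$. The geometric monodromy of the points of $D_t$ is $\mathfrak S_M$ \cite[Chapter~III, \S1]{ACGH}. Hilbert subsets of $K^e$ contain Hilbert subsets of $\Q^e$, and the latter satisfy weak approximation (\cite[Chapter~9]{Lang}, \cite[Chapter~3]{Serre}). So there is $t\in\Q^e$, arbitrarily close to $0$ at each $p_i$, such that $D_t\subset C$ has Galois group $\mathfrak S_M$ over $K$. By the implicit function theorem, $D_t$ has a point in each $U_i$. Since $D_t$ is a single Galois orbit, it lies in $B$.
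\end{proof}

\subsection{Analytic arcs}

Consider a fibration in standard form, where $X$ may be a point. Spread out all the data, with their stated properties, over a finitely generated ring $R$ with fraction field $K$. We arrange that the fibers of $Y^0$ over $\operatorname{Spec}R$ are nonempty and geometrically irreducible. By \cite{Cassels} there is an embedding $\iota:R\to\Z_p$ for some odd prime $p$. Bars denote the special fibers over $\overline\F_p$, and $\D$ is the closed unit disc over $\C_p$.

We use the following consequence of Hrushovski's twisted Lang--Weil estimate (see \cite{Amerik,Var}).

\smallskip
\noindent(H) \emph{For a dominant rational self-map of a variety over $\overline\F_p$, each dense open subset of its domain contains a periodic cycle.}
\smallskip

\begin{lem}\label{lem:arc}
Let $\bar y$ be a periodic point whose orbit lies in $\bar Y^0$. There are $m\geq 1$ and a nonempty open set $U\subset Y(\C_p)$ of points reducing to $\bar y$ with the following property. For each $u\in U$ there is an analytic map $\gamma:\D\to U$ with $\gamma(j)=f^{mj}(u)$ for all integers $j\geq0$.
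\end{lem}

\begin{proof}
Work over an unramified extension of $\Z_p$, with local coordinates $z$ centered at a lift of $\bar y$. The return map is a tuple $\phi(z)$ of integral power series with $\phi(0)\equiv0\pmod p$ and invertible linear part. The map $p^{-1}\phi(pz)$ reduces to an invertible affine map over a finite field. So one of its iterates is the identity modulo $p$. By \cite{Poonen}, the powers of this iterate are interpolated by restricted power series in $z$ and $j$. Take $U=\{|z|\le|p|\}$.
\end{proof}

In particular, the points whose orbit stays in a given dense open set form a large set. It follows that adelic goodness is a birational property and implies goodness. It is also unchanged when the map is replaced by an iterate, since this affects neither the density of an orbit nor the existence of a nonconstant invariant function.

Call $y\in Y(k)$ \emph{admissible} if its orbit lies in $Y^0$ and every infinite subsequence of $(f^j(y))_j$ is Zariski dense in $Z_y$. Then $Z_y$ is irreducible, and $f(y)$ is admissible with $Z_{f(y)}=Z_y$. A nonzero analytic function on $\D$ has finitely many zeros. So every point satisfying the condition $(\iota,U)$ of Lemma~\ref{lem:arc} is admissible for $f^m$.

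\subsection{Totally invariant subvarieties}

\begin{lem}\label{lem:smooth}
Suppose that the orbit of $y$ lies in $Y^0$ and that $Z=Z_y$ is irreducible. Then $Z$ is smooth, and $f|_Z$ is \'etale, at each point of the orbit. If $Z$ is a multisection, then $\pi|_Z$ is \'etale at $y$.
\end{lem}

\begin{proof}
Every tail of the orbit is dense in $Z$, so it is enough to work at $y$. Choose $j$ such that $Z$ is smooth at $f^j(y)$. Near $y$, the scheme $f^{-j}(Z)$ is smooth of dimension $\dim Z$ and contains $Z$, so it equals $Z$. Thus $Z$ is smooth along the orbit. The map $f|_Z$ is \'etale there because its differential is injective. For the last assertion, choose $j$ such that $\pi|_Z$ is \'etale at $f^j(y)$, and use $\pi\circ f^j=g^j\circ\pi$.
\end{proof}

Choose a dense open set $Y^1\subseteq Y$ such that $f:V\to Y^1$ is finite, where $V=Y^0\cap f^{-1}(Y^1)$. We call a subvariety $Z$ \emph{totally invariant} if $V\cap f^{-1}(Z)=V\cap Z\neq\emptyset$. In that case $\deg(f|_Z)=\deg f$. By a theorem of Cantat \cite{Cantat} (see also \cite{BMT}), if $k(Y)^f=k$, then only finitely many hypersurfaces are totally invariant.

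\begin{pro}\label{pro:total}
Assume that $k(Y)^f=k$, and replace $f$ by an iterate for which Lemma~\ref{lem:arc} holds with $m=1$ at some point $\bar y$. Then there is a large set $A_f$ of admissible points $y$ such that $Z_y$ is totally invariant and is not a hypersurface.
\end{pro}

\begin{proof}
The set $A$ of admissible points is large. Let $\rho:W\to Y^1$ be a Galois closure of $f:V\to Y^1$, and let $\rho_i:W\to V$ be its lifts. The set $\rho\left(\bigcap_i\rho_i^{-1}(A)\right)$ is large. Let $y$ belong to it. All preimages of $y$ in $V$ are admissible. Hence $y$ is admissible, and all these preimages have orbit closure $Z:=Z_y$. In particular they lie on $Z$.

The scheme $Z'=V\cap f^{-1}(Z)$ is finite and \'etale over $Z\cap Y^1$, so each of its irreducible components contains a preimage of $y$. By Lemma~\ref{lem:smooth}, $Z'$ is smooth at these points. They all lie on the component $V\cap Z$, so $Z'=V\cap Z$. It remains to remove the finitely many totally invariant hypersurfaces from our large set.
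\end{proof}

\begin{cor}\label{cor:easy}
Theorem~\ref{thm:main} holds if $n\le1$, and also if $n=2$ and $\deg f>\deg g$.
\end{cor}

\begin{proof}
We may assume that $k(Y)^f=k$, and then $k(X)^g=k$. Apply Proposition~\ref{pro:total} to $Y$ over a point, with $Y^0$ so small that $\pi$ is regular on it and maps it into the domain of $g$. If $A\subseteq A_f$ is large, then so is $\pi(A)$. So there is $y\in A$ such that $\pi(y)$ has a dense orbit. Then $Z_y$ dominates $X$ and is not a hypersurface, so $Z_y=Y$ when $n\le1$. When $n=2$, the only other possibility is a multisection. It would give $\deg f=\deg(f|_{Z_y})=\deg g$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:high}}

We may assume that $k(Y)^f=k$.

\smallskip
{\bf Case (i).} We may take $X^0$ affine and $Y^0=\{(x,y)\in Y:x\in X^0,\ Q(x,y)\ne0\}$, where $Q$ is a form of degree $a\ge1$ in $y$. Let $x$ be any point whose orbit $(x_m)$ is dense and lies in $X^0$. We show that a large set of points of $Y_x$ have a dense orbit contained in $Y^0$. This gives both assertions. (For general $k$, apply it over the algebraic closure of a finitely generated field of definition of all the data and of $x$.)

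Let everything, including $x$, be defined over $K$. By specialization from the generic fiber, $F^m_x$ is given by a linear system of divisors of degree at most $d_1(m)$. An effective divisor of bounded degree on $Y_x$ is part of a hypersurface section of bounded degree. Hence $F^m_x=[P_m]$, where $P_m$ is a tuple of forms over $K$ of a degree $e$ independent of $m$.

Let $A$ be the set of $y\in Y_x(k)$ at which no $K$-form of degree $ae$ vanishes, unless it vanishes on $Y_x$. This set is large. Indeed, choose finitely many points of $Y_x(\C_p)$ on which evaluation of forms of degree $ae$ on $Y_x$ is injective. This property persists when the points move in small open sets $U_i$, and a point satisfying all the $(\iota,U_i)$ lies in $A$.

For $y\in A$ we have $Q(x_m,P_m(y))\neq0$. By induction, $f^m(y)=(x_m,[P_m(y)])\in Y^0$ for all $m$. Let $\Lambda$ be the Zariski closure of $\{(x_m,P_m)\}$ in the product of $X$ with the space of tuples of forms. Then $Z_y$ is the closure of
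$$\{(x',[P(y)]):(x',P)\in\Lambda,\ P(y)\ne0\}.$$
These sets form a constructible family as $y$ varies. So there are linearly independent $\varphi_1,\dots,\varphi_s\in\OO(Y^0)$ such that, whenever $y\in A$ and $Z_y\ne Y$, some nonzero linear combination of them vanishes on the orbit of $y$.

Since $k(Y)^f=k$, Casorati's criterion shows that $\Delta=\det(\varphi_i\circ f^{j-1})_{1\le i,j\le s}$ is nonzero. As $(x_m)$ is dense, $\Delta\circ F_x^m$ is nonzero on $Y_x$ for some $m$. Every $y\in A$ with $\Delta(f^m(y))\ne0$ has $Z_y=Y$.

\smallskip
{\bf Case (ii).} Apply Proposition~\ref{pro:total} to an iterate of $f$. In any large set we find $y$ such that its orbit closure $Z$ under this iterate is totally invariant and dominates $X$. Hypothesis (ii) concerns $f$ itself, so let $Z^*$ be the union of the finitely many images of $Z$ under $f$. Their degrees over one another are at most $\deg f$, and hence equal to $\deg f$ by total invariance. Suppose that $Z$ has relative dimension $r<n$, and choose $m$ with $d_r(m)<\delta^m$.

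A general point of each component of $Z^*$ has $(\deg f)^m$ preimages in $Z^*$ at which $f^m$ is \'etale. They lie in $(\deg g)^m$ fibers of $\pi$, and each fiber contains at most $\delta^m$ of them. So each contains exactly $\delta^m$. Take $x$ general and put $e=\deg Z^*_x=\deg Z^*_{g^m(x)}$. A general linear space of codimension $r$ meets $Z^*_{g^m(x)}$ in $e$ general points. Its strict preimage under $F^m_x$ therefore meets $Z^*_x$ in at least $\delta^me$ isolated points. B\'ezout's inequality gives $\delta^me\le d_r(m)e$, a contradiction. Thus $Z=Y$. \qed

\section{Invariant multisections}\label{s:multi}

\subsection{Finite groups}

Call a finite group \emph{$c$-bounded} if it has a subnormal series with at most $c$ factors, each of which is cyclic or has order at most $c$. Subquotients of such a group are $c$-bounded.

\begin{lem}\label{lem:group}
For each $c$ there is $M_0\ge5$ such that, if $\Gamma$ is $c$-bounded and $M\ge M_0$, then the alternating group $\mathfrak A_M$ is not a subquotient of $\Gamma\rtimes\Aut(\Gamma)$.
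\end{lem}

\begin{proof}
A simple subquotient of a group extension is a subquotient of the kernel or of the quotient. The assertion is clear for $\Gamma$, so we consider $\Aut(\Gamma)$. Take a maximal chain of characteristic subgroups of $\Gamma$. Its factors are characteristically simple and $c$-bounded. So each has order at most $c^c$, or is $\F_\ell^s$ with $\ell$ prime and $s\le c^2$. The automorphisms acting trivially on all the factors form a solvable group.

It remains to treat $\GL_s(\F_\ell)$. Choose $q\in\{2,3\}$ different from $\ell$. The $q$-subgroups of $\GL_s(\F_\ell)$ are monomial over $\overline\F_\ell$, so their derived length is bounded in terms of $s$. The derived length of a Sylow $q$-subgroup of $\mathfrak A_M$ tends to infinity with $M$.
\end{proof}

\subsection{Covers to which the map lifts}\label{ss:covers}

Let $E=k(X)$, and extend $g^*$ to an automorphism $\tilde g$ of $\overline E$. A finite Galois extension $T/E$ is \emph{stable} if $\tilde g(T)\subseteq T$. This does not depend on the choice of $\tilde g$, and a compositum of stable extensions is stable. If $k(X)^g=k$, then $\tilde g$ fixes only constants, because the minimal polynomial over $E$ of a fixed element has invariant coefficients.

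The next proof uses the following two theorems over $\C$. We apply them, and other results over $\C$, through an embedding of $k$.

\smallskip
\noindent(M) \cite{OAIb,OAIc} \emph{A projective klt pair $(V,\Delta)$ with rational boundary and $K_V+\Delta$ pseudo-effective has a minimal model on which the log canonical divisor is semiample.}

\smallskip
\noindent(A) \cite{OAIa} \emph{A smooth projective variety of Kodaira dimension $0$ has a virtually abelian fundamental group.}
\smallskip

We also use the theorem of Nakayama and Zhang \cite[Theorem~A]{NZ} that a dominant rational self-map acts with finite order on the base of the Iitaka fibration. Thus a pair without nonconstant invariant functions has Kodaira dimension at most $0$.

\begin{pro}\label{pro:covers}
If $k(X)^g=k$, then there is $c$ such that $\Gal(T/E)$ is $c$-bounded for every stable $T$.
\end{pro}

\begin{proof}
Let $T'\subseteq T$ be the function field of the base of the maximal rationally connected fibration. By \cite{GHS} it is the largest non-uniruled subfield of $T$ over $k$. So it increases with $T$ and is preserved by all $k$-endomorphisms. It is also algebraically closed in $T$. Choose a stable $T_0$ for which $T_0'$ has maximal transcendence degree. It suffices to bound $\Gamma=\Gal(T/T_0)$ for all sufficiently large stable $T\supseteq T_0$.

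We have $T'\cap T_0=T_0'$. So $T'/T_0'$ is Galois, and its group $G_T$ is a quotient of $\Gamma$. The kernel of $\Gamma\to G_T$ acts faithfully on a rationally connected variety of dimension at most $\dim X$. By \cite[Theorem~4.2]{PS} and \cite{Birkar}, a subgroup of bounded index fixes a point of a smooth equivariant model, and hence acts faithfully on the tangent space there. By Jordan's theorem, the kernel is $c$-bounded with $c$ depending only on $\dim X$.

We now bound $G_T$. Let $V$ be a smooth projective equivariant model of $T'$. Its canonical class is pseudo-effective \cite{BDPP}, so $\kappa(V)=0$ by (M) and \cite{NZ}. In particular $T_0'$ has a $\Q$-factorial terminal model $V_0$ with a nowhere vanishing pluricanonical form $\omega$. This form is regular on every smooth model, and it vanishes along every divisor exceptional over $V_0$.

The quotient $V/G_T$, with its orbifold branch divisor, is a klt pair of Kodaira dimension $0$. By (M) it has a minimal model $(Q_T,\Delta_T)$ with $K_{Q_T}+\Delta_T\sim_\Q0$. Both $\Delta_T$ and the divisor of $\omega$ on $Q_T$ are effective, so both are zero. Hence each prime divisor of $Q_T$ is unramified in $T'$ and appears on $V_0$. So $V_0\dra Q_T$ is a birational contraction, and it contracts all the prime divisors of $V_0$ which ramify in $T'$. By the negativity lemma the contracted divisors are numerically independent. Their number is therefore at most the Picard number of $V_0$.

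Choose $T_1$ for which the number of ramified divisors of $V_0$ is maximal, and put $Q=Q_{T_1}$. For $T\supseteq T_1$ no new divisor ramifies, so $T'$ is unramified in codimension one over $Q$. By purity, $G_T$ is a quotient of $\pi_1^{\text{\'et}}(Q_{\rm reg})$. By \cite[Theorem~1.5]{GKP} there is a finite cover $Q^+\to Q$, \'etale in codimension one, with $\pi_1^{\text{\'et}}(Q^+_{\rm reg})=\pi_1^{\text{\'et}}(Q^+)$. A resolution of $Q^+$ has Kodaira dimension $0$, and its fundamental group surjects onto that of $Q^+$. By (A), the group $\pi_1^{\text{\'et}}(Q_{\rm reg})$ has an open abelian subgroup which is topologically finitely generated. This bounds all the $G_T$.
\end{proof}

The next lemma is needed only for the last assertion of Remark~\ref{rem:scope}.

\begin{lem}\label{lem:classical}
Proposition~\ref{pro:covers} can be proved without \emph{(M)} and \emph{(A)} for pairs obtained by successive fibrations of relative dimension at most $2$ from a point, or from a pair which is generically finite onto an abelian variety.
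\end{lem}

\begin{proof}
If $X$ is generically finite onto an abelian variety, then $X$ and its stable covers have Kodaira dimension $0$. By \cite{Kaw} they are birational to abelian varieties. So the covers are isogenies, and their groups are abelian with at most $2\dim X$ generators.

Now let $(Y,f)\to(X,g)$ be a fibration with $n\le2$ and $k(Y)^f=k$, and assume the conclusion for $X$. Let $T/k(Y)$ be stable, and let $E'$ be the algebraic closure of $k(X)$ in $T$. Then $E'/k(X)$ is Galois and stable. So it suffices to bound the finite subgroups of $\Bir(S)$, where $S$ is the geometric generic fiber of $T/E'$.

No invariant intermediate fibration of $T/E'$ has positive-dimensional fibers of general type. Otherwise its fiber maps would be birational, as general fibers have equal volumes. Its moduli map would then be invariant, and hence constant. If $S_0$ denotes the common fiber, the resulting map to $S_0/\Bir(S_0)$ would give nonconstant invariant functions.

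Apply this to $S$ and, if $S$ is irrational ruled or $\kappa(S)=1$, to the base of its canonical fibration. We find that $S$ is a curve of genus at most one, a surface canonically fibered in such curves over such a curve, a rational surface, or a surface with $\kappa=0$. A uniform bound is clear in the first two cases, and it follows from \cite{PS} in the third. In the fourth, lift the group to the canonical K3 or abelian cover of the minimal model. Then apply Minkowski's bound to the action on cohomology, whose kernel is trivial or consists of translations.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conj}}

Take $c$ from Proposition~\ref{pro:covers} and $M_0$ from Lemma~\ref{lem:group}. The varieties $Z_i:=Z_{y_i}$ are Galois conjugate, so they are all multisections. By Lemma~\ref{lem:smooth}, $Z_i\to X$ is \'etale at $y_i$. This embeds $E_i:=k(Z_i)$, over $E$, in the fraction field $\Omega$ of $\widehat\OO_{X,x}$. Let $h_i$ be the endomorphism of $E_i$ induced by $f$. Since $x\in X(K)$, the group $\Gal(k/K)$ acts on $\Omega$, preserving $E$, and
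$$\sigma(E_i)=E_{\sigma(i)},\qquad\sigma h_i\sigma^{-1}=h_{\sigma(i)}.$$

As $\delta=1$, the \'etale map $(\pi,f):Y^0\to X^0\times_{g,X}Y$ is an open immersion. Hence $E_i=E\cdot h_i(E_i)$. Let $a$ be a primitive element of $E_i/E$, with minimal polynomial $P$. Then $h_i(a)$ is again primitive, and its minimal polynomial is $g^*P$. So $P$ and $g^*P$ have the same splitting field, which is therefore stable. It follows that the Galois closure $T$ of $E':=E_1\cdots E_M$ over $E$ is stable. Thus $\Gamma=\Gal(T/E)$ is $c$-bounded.

Let $G$ be the group of automorphisms of $T$ which agree on $E'$ with an element of $\Gal(k/K)$. It surjects onto $\mathfrak S_M$ and normalizes $\Gamma$. By Lemma~\ref{lem:group}, the kernel of $G\to\Aut(\Gamma)$ has nontrivial image in $\mathfrak S_M$. This image is normal, so it is transitive. Elements of the kernel normalize every subgroup of $\Gamma$, and so they preserve every field between $E$ and $T$. Therefore $E_1=\dots=E_M=E'$.

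Let $\mathcal H$ be the set of endomorphisms of $E'$ which extend $g^*$. They correspond to the roots in $E'$ of the irreducible polynomial $g^*P$. So $\Gamma':=\Aut(E'/E)$ acts simply transitively on $\mathcal H$ by left composition. The action of $\Gal(k/K)$ on $\mathcal H$ by conjugation normalizes this action, so it factors through $\Gamma'\rtimes\Aut(\Gamma')$. The group $\Gamma'$ is a subquotient of $\Gamma$. As before, the kernel of the Galois action on $\mathcal H$ is transitive on the indices. Therefore $h_1=\dots=h_M$.

The equality $E_i=E_1$ now defines a birational map $\psi:Z_1\dra Z_i$ over $X$ which commutes with $f$. Since $\OO_{Z_i,y_i}=E_i\cap\widehat\OO_{X,x}$, it is a local isomorphism taking $y_1$ to $y_i$. The map $\psi\circ f^j=f^j\circ\psi$ is regular at $y_1$, and $f^j|_{Z_1}$ is \'etale there. By faithful flatness, $\psi$ is regular at $f^j(y_1)$, with value $f^j(y_i)$. \qed

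\section{Fibers of dimension two}\label{s:surf}

In Sections~\ref{ss:types} and~\ref{ss:modp} we consider a fibration with $n=2$ and $\delta=1$. We write $d(m)=d_1(m)$, and $H$ is the hyperplane class. For a surface $S$, let $\mathcal N(S)$ be the direct limit of the spaces $\NS(S')_\R$ over its smooth projective models $S'$.

\subsection{Classification of the fiber maps}\label{ss:types}

\begin{pro}\label{pro:types}
After replacing $f$ by an iterate and changing the standard form, one of the following holds:
\begin{enumerate}
\item[(a)] $d(m)$ is bounded;
\item[(b)] $\pi$ is a composition of two extensions of relative dimension one;
\item[(c)] $d(2)\ge4d(1)$;
\item[(d)] $Y^0=\pi^{-1}(X^0)$, the fiber maps are isomorphisms, and $d(m)$ is unbounded.
\end{enumerate}
\end{pro}

\begin{proof}
If $d(2m)\ge4d(m)$ for some $m$, then (c) holds for $f^m$. So we may assume that $d(2^j)\le4^jd(1)$ for all $j$, and that $d(m)$ is unbounded.

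Let $S$ be the generic fiber over $\overline E$, where $E=k(X)$. Then $f^*\otimes\tilde g$ is an automorphism of its function field $k(Y)\otimes_E\overline E$. It defines a \emph{twisted} birational self-map $F$ of $S$. This is an ordinary birational map to a conjugate of $S$, followed by the isomorphism of schemes from that conjugate to $S$. The latter preserves intersection numbers and canonical classes. The group $\Gal(\overline E/E)$ also acts by twisted maps. All these maps act on $\mathcal N(S)$ by isometries which preserve nefness. The classes $H_m=(F^m)^*H$ are Galois invariant, and $d(m)=H_m\cdot H$.

\smallskip
{\bf Step 1: a stable model.} Choose a model $S'$ and a resolution $\alpha,\beta:\Sigma\to S'$ of $F$, with $\beta=F\circ\alpha$, such that the difference of the Picard numbers of $\Sigma$ and $S'$ is minimal. Let $I(\cdot)$ denote the indeterminacy locus. We claim that there is no orbit segment $p_0,\dots,p_l$ in $S'$, with $l\ge0$, such that $p_0\in I(F^{-1})$ and $p_l\in I(F)$.

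In a shortest such segment the points are distinct, and $F$ is a local isomorphism at $p_j$ for $j<l$. The ideals $\beta^{-1}\mathfrak m_{p_0}$ and $\alpha^{-1}\mathfrak m_{p_l}$ are invertible. For $j<l$, the ideal $\alpha^{-1}\mathfrak m_{p_j}=\beta^{-1}\mathfrak m_{p_{j+1}}$ becomes invertible after at most one blow-up. So if we blow up the $l+1$ points $p_j$, at most $l$ blow-ups of $\Sigma$ resolve the new map. This contradicts minimality.

The claim says that $F$ is algebraically stable on $S'$. Thus, with $B=\alpha_*\beta^*$ acting on $\NS(S')$, the class $B^mD$ is the projection of $(F^m)^*D$ to $\NS(S')_\R$.

\smallskip
{\bf Step 2: an invariant class.} Let $L$ be ample on $S'$. The numbers $\|B^m\|$, $B^mL\cdot L$ and $d(m)$ are comparable up to constant factors. So the spectral radius of $B$ is at most $1$. By Kronecker's theorem, after passing to an iterate its eigenvalues lie in $\{0,1\}$. For large $m$, the class $B^mL$ is then a nonconstant polynomial in $m$. Its leading coefficient $\theta$ is nef and nonzero, and $B\theta=\theta$.

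In $\mathcal N(S)$ we have $F^*\theta=\theta+e$, with $e$ exceptional over $S'$. Since $F^*$ is an isometry, $e^2=0$, and so $e=0$. Hence $\theta\cdot H_m$ is constant. A nef and big class cannot have bounded intersection with the $H_m$, because $d(m)$ is unbounded. So $\theta^2=0$, and $(\theta+\tau^*\theta)^2=0$ for each $\tau\in\Gal(\overline E/E)$. By the Hodge index theorem, $\tau^*\theta$ is proportional to $\theta$. Intersecting with $H$ gives $\tau^*\theta=\theta$.

\smallskip
{\bf Step 3: conclusion.} Contract $(-1)$-curves orthogonal to $\theta$ until none is left. We obtain a model $S_0$ with $\theta\in\NS(S_0)_\R$. Suppose that the group generated by $F$ and $\Gal(\overline E/E)$ acts by morphisms on $S_0$. Then $S_0$ descends to $E$, and spreading it out gives (d).

Otherwise some element of this group has a nontrivial minimal resolution $\alpha,\beta:\Sigma\to S_0$, and $\alpha^*\theta=\beta^*\theta$. There is a $(-1)$-curve contracted by $\alpha$ but not by $\beta$. Its image $C$ under $\beta$ satisfies $\theta\cdot C=0$ and $K_{S_0}\cdot C<0$. The Hodge index theorem gives $C^2\le0$, and $C$ is not a $(-1)$-curve. Hence $C^2=0$. So $C$ is a fiber of a ruling $S_0\to C_0$, and its class is proportional to $\theta$. The ruling is determined by $\theta$, so the field $\overline E(C_0)$ is preserved by $F$ and by $\Gal(\overline E/E)$. Then $\overline E(C_0)\cap k(Y)$ is preserved by $f^*$ and has transcendence degree one over $E$. This is (b).
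\end{proof}

\subsection{Reduction modulo $p$}\label{ss:modp}

\begin{lem}\label{lem:infinite}
In cases \emph{(c)} and \emph{(d)}, the integral model can be chosen with the following property. If $\bar x$ has period $l$ and its orbit lies in $\bar X^0$, then the birational self-map $F^l_{\bar x}$ of $\bar Y_{\bar x}$ has infinite order.
\end{lem}

\begin{proof}
Put $P_j=(F^j_{\bar x})^*H\in\mathcal N(\bar Y_{\bar x})$ and $a_j=P_0\cdot P_j$. It suffices to show that $(a_j)$ is unbounded. In case (d) we have $a_j=d(j)$, since intersection numbers of line bundles are constant in a flat family.

In case (c), spread out a common resolution of the first two iterates on the generic fiber. After shrinking the integral model of $X^0$, we get $P_{j-1}\cdot P_j=d(1)$ and $P_{j-1}\cdot P_{j+1}=d(2)$ for all $j\geq1$.

Any four nef classes $D_i$ satisfy Ptolemy's inequality $u\le v+w$, where $u,v,w\ge0$ are given by
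$$u^2=(D_1\cdot D_3)(D_2\cdot D_4),\quad v^2=(D_1\cdot D_2)(D_3\cdot D_4),\quad w^2=(D_1\cdot D_4)(D_2\cdot D_3).$$
Indeed, their Gram matrix has at most one positive eigenvalue, and this remains true when its nonnegative diagonal is replaced by zero. The new matrix has trace zero, so its determinant
$$-(u+v+w)(v+w-u)(u+w-v)(u+v-w)$$
is at most $0$. This excludes $u>v+w$.

Applied to $P_0,P_{j-1},P_j,P_{j+1}$, the inequality gives $2\sqrt{a_j}\le\sqrt{a_{j-1}}+\sqrt{a_{j+1}}$. Since $a_2>a_1$, the convex sequence $(\sqrt{a_j})$ is unbounded.
\end{proof}

Let $\Phi$ be a birational self-map of a smooth projective surface $S$ over $\overline\F_p$, which is an open immersion on a dense open set $S^0$. In the next two lemmas, a point is \emph{periodic} if it is periodic and its orbit lies in $S^0$. A curve is periodic if its generic point is.

\begin{lem}\label{lem:point}
If $\Phi$ has infinite order, then there is a periodic point $\bar y$ with $\Phi(\bar y)\ne\bar y$ such that either its period is not a power of $p$, or it lies on no periodic curve.
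\end{lem}

\begin{proof}
If there are finitely many periodic curves, apply (H) away from them and from the fixed locus. So assume that there are infinitely many, and let everything be defined over $\F_q$. Summing over orbits of $\Phi$ and of Frobenius, we get infinitely many divisors $D_i$ over $\F_q$, without common components, such that $\Phi^*D_i=D_i$ on $S^0$.

We argue as in \cite{Cantat,BMT}. The Picard group of $S$ over $\F_q$ is finitely generated. So the functions whose divisor lies in $\sum\Z D_i$ form a group of infinite rank. The homomorphism $\varphi\mapsto(\varphi\circ\Phi)/\varphi$ sends this group to the finitely generated group of units on $S^0$ over $\F_q$. Hence there is a nonconstant invariant function $\varphi$.

An iterate $\Psi$ of $\Phi$ acts with infinite order on the normalization of a component of the geometric generic fiber of $\varphi$. This curve has genus at most one. After a further iteration, and over a finite extension $\kappa$ of $\F_q(\varphi)$, the map $\Psi$ is translation by a nontorsion point $P\in G(\kappa)$. Here $G$ is $\G_m$ or an elliptic curve, since $\G_a$ is torsion.

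For each large prime $\ell$ there is a place $b_\ell$ of $\kappa$ at which $P$ specializes to a point of order $\ell$. For $\G_m$ this holds because $P$ is nonconstant. For an elliptic curve, fix a Weierstrass equation with first coordinate $\xi$. The degree of $\xi(\ell P)$ tends to infinity, by Northcott's theorem. At a fixed place $b$, the profinite group $G(\kappa_b)$ has an open pro-$p$ subgroup. So for large $\ell$ the points $\ell P$ and $P$ generate the same closed subgroup, and the pole order of $\xi(\ell P)$ at $b$ is bounded. Thus for large $\ell$, the function $\xi(\ell P)$ has a pole at a place of good reduction where $\xi(P)$ has none, as required.

The places $b_\ell$ are distinct. So for large $\ell$, the equivariant dominant map from a model of $G$ to $S$ is defined at a general point of the fiber over $b_\ell$. The image of such a point is not fixed by $\Psi$, and its $\Phi$-orbit lies in $S^0$. It has period $\ell$ under $\Psi$, so its period under $\Phi$ is divisible by $\ell\neq p$.
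\end{proof}

\begin{lem}\label{lem:noarc}
Let $\bar x\in\bar X^0$ be fixed by $g$. Let $\bar y$ be as in Lemma~\ref{lem:point}, for $\Phi=F_{\bar x}$ and $S^0=\bar Y^0_{\bar x}$. Then there is no analytic map $s:\D\to Y_{\C_p}$ such that $s(0)$ reduces to $\bar y$, all points of $\pi(s(\D))$ reduce to $\bar x$, and $s(j)=f^j(s(0))$ for all integers $j\geq0$.
\end{lem}

\begin{proof}
Suppose that $s$ exists. Since $s(p^j)\to s(0)$, the period of $\bar y$ is a power of $p$. We will find a periodic curve through $\bar y$, which is a contradiction.

Choose integral coordinates on $\P^N$ with $\bar y=[1:0:\dots:0]$. Let $w_1,\dots,w_N$ be the affine coordinates of $s$. They lie in the field $\mathcal M$ of meromorphic functions on $\D$. Consider $\mu=\max_i|w_i|$ on the segment from $0$ to $1$ in the Berkovich disc. We have $\mu(0)<1\le\mu(1)$, because $\Phi(\bar y)\ne\bar y$. Let $\zeta$ be the first point where $\mu=1$. The function $\mu$ is piecewise monomial in the radius, and it is not constant just before $\zeta$. So $\zeta$ corresponds to a disc whose radius lies in $|\C_p^*|$. It defines a valuation ring $\OO_\zeta\subset\mathcal M$ with residue field $\overline\F_p(u)$.

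The reductions of the $w_i$ at $\zeta$ are not all zero. They all vanish at the point of $\P^1$ given by the direction from $\zeta$ towards $0$, since $\mu<1$ just before $\zeta$. Hence $s\in Y(\OO_\zeta)$ reduces to a nonconstant map $\bar s:\P^1\to\bar Y_{\bar x}$, whose image $C$ contains $\bar y$.

Let $l$ be a large power of $p$. The first $l$ iterates of $\bar y$ lie in $S^0$, so the same holds for the generic point of $C$. The meromorphic identity $f^l(s(t))=s(t+l)$ holds, because it holds at all integers $t\ge0$. Translation by $l$ preserves $\OO_\zeta$ and acts trivially on its residue field. Therefore $\Phi^l\circ\bar s=\bar s$, and $C$ is periodic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $k(Y)^f=k$. By Corollary~\ref{cor:easy} we may take $n=2$. The algebraic closure of $k(X)$ in $k(Y)$ defines an extension of $(X,g)$ of relative dimension $0$, which is adelically good by the same corollary. So we may assume that $\pi$ is a fibration, and also that $\delta=1$. Apply Proposition~\ref{pro:types}. Case (a) follows from Theorem~\ref{thm:high}(i), and case (b) from two applications of Corollary~\ref{cor:easy}.

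In cases (c) and (d), fix an integral model as in Lemma~\ref{lem:infinite}, with its embedding $\iota$ into $\Z_p$. By (H) there is a periodic point $\bar y_1$ whose orbit lies in $\bar Y^0$. Replace $f$ by an iterate, so that Lemma~\ref{lem:arc} holds with $m=1$ on an open set $U_1$ of points reducing to $\bar y_1$. Then $\bar y_1$ and $\bar x:=\pi(\bar y_1)$ are fixed, and $F_{\bar x}$ has infinite order. Let $\bar y_2\in\bar Y_{\bar x}$ be given by Lemma~\ref{lem:point}, and let $U_2$ be the set of points reducing to $\bar y_2$. For this iterate, take $A_f$ from Proposition~\ref{pro:total} and $M_0$ from Theorem~\ref{thm:conj}.

Let $A\subseteq A_f$ be large. We must find a point of $A$ with a dense orbit. Since $(X,g)$ is adelically good, there is a point $x$ with a dense orbit which satisfies $(\iota,\pi(U_1))$ and for which $A\cap Y_x$ is large. Enlarge $K$ and extend $\iota$ so that:
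\begin{itemize}
\item $x\in X(K)$ and $\iota(x)\in\pi(U_1)$;
\item $A\cap Y_x\supseteq\rho(B)$, where the dominant morphism $\rho:W\to Y_x$ and the basic set $B$ are defined over $K$.
\end{itemize}
The fiber over $\iota(x)$ meets $U_1$. It also meets $U_2$, by Hensel's lemma. So we may add the local conditions $(\iota,\rho^{-1}(U_1))$ and $(\iota,\rho^{-1}(U_2))$ to those defining $B$.

Lemma~\ref{lem:sym} gives $w_1,\dots,w_M\in B$, with $M\ge M_0$ and Galois group $\mathfrak S_M$. Put $y_i=\rho(w_i)\in A$. Fix an extension of $\iota$ to $k$. Any other extension differs from it by an element of $\Gal(k/K)$, so after renumbering we have $y_1\in U_1$ and $y_2\in U_2$.

The variety $Z_{y_1}$ dominates $X$ and is not a hypersurface. Suppose that $Z_{y_1}\ne Y$. Then it is a multisection, and Theorem~\ref{thm:conj} provides $\psi:Z_{y_1}\dra Z_{y_2}$. Let $\gamma:\D\to U_1$ interpolate the orbit of $y_1$. Its image lies in $Z_{y_1}$, and $\psi$ is regular at $\gamma(0)$, so $s=\psi\circ\gamma$ is meromorphic. Its component in $X$ is $\pi\circ\gamma$. Its component in $\P^N$ extends to all of $\D$ once common zeros are removed. Thus $s$ is analytic, $\pi(s(\D))$ reduces to $\bar x$, and $s(j)=f^j(y_2)$ for all $j\geq0$. This contradicts Lemma~\ref{lem:noarc}. Hence the orbit of $y_1$ is Zariski dense in $Y$. \qed

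\subsection{Proof of Corollary~\ref{cor:main}}

Here $k$ is arbitrary. Assume that there is no nonconstant invariant function, and fix a dense open set. All the data descend to an algebraically closed subfield of finite transcendence degree, and Zariski density is preserved by extension of the field. So it suffices to prove adelic goodness over such a subfield.

For (1), start from a point and apply Theorem~\ref{thm:main} or Theorem~\ref{thm:high} to each block in turn.

For (2), the map $f$ induces a surjective endomorphism $g$ of the Albanese variety $X$, which preserves the image of $Y$. If this image were a proper subvariety, it would have positive Kodaira dimension by Ueno's theorem, and \cite{NZ} would give a nonconstant invariant function. So $(Y,f)\to(X,g)$ is an extension of relative dimension at most $2$. The pair $(X,g)$ is adelically good by \cite{Xie25}, and Theorem~\ref{thm:main} applies. \qed

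\end{document}
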